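\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{rem}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\eps}{\epsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\PCSA}{\textsf{PCSA}}
\newcommand{\AMS}{\textsf{AMS}}

\title{The Price of Deletions:\\
Exact Leading Constants for Cardinality\\ and Second Moment Estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many bits does it take to count the distinct elements of a stream with
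standard error $\eps$? Pettie and Wang asked for the answer \emph{including its
leading constant}, and found it for linearizable sketches of insertion-only
streams. We find it for streams with insertions and deletions, with no
assumption on the algorithm. Let $n$ be the size of the universe and $m$ the
length of the stream.
\begin{itemize}
\item For $m\ge n^{20}$, the space complexity of Cardinality Estimation is
\[
  \left(\frac{6}{\pi^2}+o(1)\right)\eps^{-2}\,\ln n\,\log_2\log_2 m
  \quad\text{bits},
\]
as $n\to\infty$ and then $\eps\to0$. The bound is attained by Flajolet and
Martin's \PCSA{} sketch over a random prime field.

\item The space complexity of estimating the second frequency moment is
$(2+o(1))\eps^{-2}\log_2 m$ bits, when $\eps\to0$, $1/\eps=m^{o(1)}$, and
$\eps^{-4}\le n\le m$. Thus the sketch of Alon, Matias, and Szegedy is optimal
up to lower order terms.

\item The constant $6/\pi^2$ comes from a sharp inequality. Summed over all
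scales, the Fisher information of any mergeable sketch is at most $\pi^2/6$
times its expected number of state changes.
\end{itemize}
The lower bounds allow a random oracle, and the upper bounds do not use one.
Both complexities were previously known only up to constant factors.
\end{abstract}

\setcounter{section}{-1}
\section{Preamble}

A lower bound with an exact constant usually comes with a list of rules: the
sketch must be mergeable, or linear, or blind to duplicates. Such a theorem also
tells a designer which rule to break. One would prefer a bound that assumes
nothing beyond the size of the memory.

Deletions make this possible. An adversary who may undo updates can bury the real
input under noise and remove the noise at the last moment. An algorithm that
survives this has little freedom left. We show that, to leading order, it can do
no better than the two sketches with which the subject began.

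\section{Introduction}\label{sect:intro}

The space needed to estimate the number of distinct elements, or the second
frequency moment, is well understood up to constant factors. But the competing
sketches for these problems often differ \emph{only} by constant factors, so such
bounds cannot say which design is best. Pettie and Wang~\cite{PW21} proposed to
decide this by weighing the Shannon entropy of a sketch against its Fisher
information. They proved that a compressed form of \PCSA~\cite{FM85}, using about
$1.98\eps^{-2}$ bits, is optimal among the \emph{linearizable} sketches of
insertion-only streams.

We carry out this program in the other standard model of streaming, the
\emph{turnstile} model, against all algorithms.

\paragraph{Problem Definition.}
A vector $x\in\Z^n$ starts at zero and receives at most $m$ updates
$x_i\gets x_i+\delta$, with $\delta\in\{-1,0,1\}$. The stream is \emph{strict} if
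$x\ge0$ at all times. At the end we must estimate a quantity $F$, which is either
the \emph{cardinality} $\lambda=\|x\|_0=|\{i: x_i\ne0\}|$ or the \emph{second
moment} $F_2=\|x\|_2^2$. An algorithm has \emph{standard error} $\eps$ if its
output satisfies $\E(\hat F-F)^2\le\eps^2F^2$ on every stream. It need not be
unbiased.

\paragraph{Models.}
An $s$-bit algorithm keeps a state in $\{0,1\}^s$ between updates. In the
\textsc{random oracle} model, the next state is an arbitrary function of the
current state, the update, the position in the stream, and a random string $\rho$
of unlimited length. The output is a function of the final state, the length of
the stream, and $\rho$. In the \textsc{standard model} the position is
unavailable and all hash functions count toward the $s$ bits. We prove lower
bounds in the first model and upper bounds in the second.

\subsection{Survey of the Turnstile Model}

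Table~\ref{table:history} lists the relevant bounds. Here and below,
$\log=\log_2$. Cardinality Estimation with deletions was introduced by Cormode,
Datar, Indyk, and Muthukrishnan~\cite{CDIM03}. Kane, Nelson, and
Woodruff~\cite{KNW10a} solved it with subsampled counters modulo a random prime.
Du, Mitzenmacher, Woodruff, and Yang~\cite{DMWY} proved that this is optimal up
to a constant factor when $1/\eps$ is at most polylogarithmic in $m$.
Wang~\cite{Wang23} defined \PCSA{} over a finite field and computed its error
explicitly. Over a large field, $k$ rows of $\log n$ counters give standard error
about $1.298/\sqrt k$ with his estimator. For a prime with $(1+o(1))\log\log m$
bits this yields the constant $2.43$ in the table.

For the second moment, the \AMS{} sketch~\cite{AMS99} keeps $2/\eps^2$ counters
of about $\log m$ bits each. Kane, Nelson, and Woodruff~\cite{KNW10b} proved it
optimal up to a constant factor.

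\begin{table}[ht]
\centering\small
\begin{tabular}{|l|l|l|}
\multicolumn{1}{l}{\textsc{Cardinality}} &
\multicolumn{1}{l}{\textsc{Space (Bits)}} &
\multicolumn{1}{l}{\textsc{Bound}}\\\hline
Kane, Nelson \& Woodruff~\cite{KNW10a}
 & $O(\eps^{-2}\log n\,(\log\eps^{-1}+\log\log m))$ & Upper\\\hline
Wang~\cite{Wang23}
 & $\approx2.43\,\eps^{-2}\ln n\log\log m$ & Upper (oracle)\\\hline
Du et al.~\cite{DMWY}
 & $\Omega(\eps^{-2}\log n\log\log m)$ & Lower\\\hline
\textbf{new}
 & $(6/\pi^2)\,\eps^{-2}\ln n\log\log m$ & Upper and lower\\\hline
\multicolumn{3}{l}{}\\[-1ex]
\multicolumn{3}{l}{\textsc{Second Moment}}\\\hline
Alon, Matias \& Szegedy~\cite{AMS99}; \cite{CCF04,TZ12}
 & $2\eps^{-2}\log m$ & Upper\\\hline
Kane, Nelson \& Woodruff~\cite{KNW10b}
 & $\Omega(\eps^{-2}\log m)$ & Lower\\\hline
\textbf{new} & $2\eps^{-2}\log m$ & Lower\\\hline
\end{tabular}
\caption{\small Bounds for turnstile streams, without lower order terms. Explicit
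constants refer to standard error $\eps$. The other rows refer to a
$(1\pm\eps)$-approximation with constant probability.}
\label{table:history}
\end{table}

\subsection{New Results}

Following~\cite{PW21}, we write
\[
  I_0=\int_0^\infty\frac{z}{e^z-1}\,dz=\frac{\pi^2}{6}.
\]

\begin{enumerate}
\item[(1)] If $n$ is large in terms of $\eps$ and $m\ge n^{20}$, the least space
in which the cardinality can be estimated with standard error $\eps$ is
\[
  \bigl(1\pm O(\sqrt\eps)\bigr)\,\frac{\ln n\cdot\log\log m}{I_0\,\eps^2}
  \quad\text{bits}
\]
(Theorems~\ref{thm:lower} and~\ref{thm:upper}). The lower bound holds even for
strict streams, and the upper bound holds for all streams.

\item[(2)] If $\eps^{-4}\le n\le m$, the least space in which the second moment
can be estimated with standard error $\eps$ is
\[
  \bigl(2\pm O(\sqrt\eps)\bigr)\,\eps^{-2}\bigl(\log m\pm O(\log\eps^{-1})\bigr)
  \quad\text{bits}
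\]
(Theorem~\ref{thm:F2}).

\item[(3)] Let $I(t)$ be the Fisher information that a mergeable sketch carries
about the Poissonized cardinality $t$. Then
\[
  \int_0^\infty t^2I(t)\,\frac{dt}{t}\;\le\;
  I_0\cdot\E(\text{number of state changes}),
\]
with equality for \PCSA{} (Theorem~\ref{thm:changes}).
\end{enumerate}

As far as we know, (1) and (2) are the first exact leading constants for these
problems that hold against unrestricted algorithms.

The lower bound in (1) has three steps. First we extract from the algorithm a
linear sketch with values in a finite abelian group, at almost no cost in size.
Next we choose the multiplicities so that this sketch reveals only a
\emph{subgroup}. The subgroup is a mergeable sketch, and each of its state
changes accounts for $\log\log m$ bits. Finally, (3) shows that accuracy $\eps$
across $\ln n$ scales takes $\eps^{-2}\ln n/I_0$ state changes.

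\begin{rem}
Result (1) is a statement about limits. It needs $\log\log m\gg\log\eps^{-1}$,
so it does not predict the size of a sketch for 64-bit keys. The constants in (1)
and (2) refer to the standard error, as in~\cite{PW21}, and both lower bounds use
deletions in an essential way.
\end{rem}

\subsection{Related Work}

Pettie, Wang, and Yin~\cite{PWY21} and Jiang, Wang, and Yao~\cite{JWY26} obtained
exact constants for martingale sketches and for sketches of fixed capacity,
respectively, again assuming linearizability. Braverman and Zamir~\cite{BZ25}
determined the complexity of $F_2$ without deletions, up to a constant factor.

Reductions from turnstile algorithms to linear sketches go back to
Ganguly~\cite{Gan08} and Li, Nguyen, and Woodruff~\cite{LNW14}; see
also~\cite{AHLW16,HLY19,KP20,JLY26}. We need one that preserves the leading
constant on streams of polynomial length. Our proof borrows several ideas:
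conditioning on the states between many random segments~\cite{HLY19}, a greedy
triangular basis~\cite{KP20}, and the extraction of fair coins from independent
summands, which is Mineka's coupling~\cite{Min73} and is used similarly
in~\cite{Vio15,DMWY}. Deleting the larger scales to expose a smaller one is the
augmented indexing device of~\cite{KNW10b,DMWY}.

The \emph{kinetic uncertainty relation} of statistical physics~\cite{DB19,NH25}
bounds $t^2I(t)$, at a single time $t$, by the expected number of jumps so far.
Result (3) charges each jump only once across all scales. Its key lemma is
analogous to the theorem of Birnbaum, Esary, and Marshall~\cite{BEM66} that a
monotone system of exponential components has an increasing average failure rate.
For related uses of Fisher information and of random walks in lower bounds,
see~\cite{BHO20,BGW20}.

\subsection{Organization}

Section~\ref{sect:prelim} fixes notation. Section~\ref{sect:changes} proves the
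inequality (3). Section~\ref{sect:linear} gives the reduction to linear sketches,
and Section~\ref{sect:lower} deduces the lower bound for cardinality. The
matching sketch appears in Section~\ref{sect:upper}. Section~\ref{sect:F2} treats
the second moment and is independent of
Sections~\ref{sect:changes}--\ref{sect:upper}. Section~\ref{sect:conclusion}
poses two problems. Three routine lemmas are proved in
Appendices~\ref{app:ode} and~\ref{app:hash}.

\section{Preliminaries}\label{sect:prelim}

\subsection{Conventions}

We assume that $\eps$ is below a small absolute constant. We write
$[B]=\{1,\ldots,B\}$, and $\TV$ for total variation distance. Entropy and mutual
information are measured in nats. To \emph{clip} a number to an interval is to
replace it by the nearest point of the interval. This does not increase its
distance to any point of the interval.

In Sections~\ref{sect:linear}--\ref{sect:upper} the error $\eps$ is fixed,
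$m\ge n^{20}$, and $o(1)$ denotes a quantity that tends to zero as $n\to\infty$,
uniformly in $m$ and in the input. The constants in $O(\cdot)$ are absolute,
except in estimates as $t\to0$, where they may depend on the sketch.

\subsection{Mergeable Sketches and Poissonization}

We use the dartboard language of~\cite{PW21}. Let $\cC$ be a finite set of
\emph{cells}. Darts hit each cell $c$ according to an independent Poisson process
of rate $p_c>0$, and $\omega_t\subseteq\cC$ is the set of cells hit by time $t$.
For a function $f$ on the subsets of $\cC$, put
\[
  D_cf(\omega)=f(\omega\cup\{c\})-f(\omega),\qquad
  L=\sum_cp_cD_c,\qquad P_t=e^{tL}.
\]
Thus $L$ is the generator of the Markov chain $(\omega_t)$. All these operators
commute. The derivative of $\E f(\omega_t)$ with respect to the mean number of
darts in $c$ is $\E D_cf(\omega_t)$. Differentiating
$\E[(P_{t-u}f)(\omega_u)^2]$ in $u$, and using
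$L(f^2)-2fLf=\sum_cp_c(D_cf)^2$, gives
\begin{equation}\label{eq:var}
  \Var f(\omega_t)=\sum_cp_c\int_0^t\E\bigl[(P_{t-u}D_cf)(\omega_u)^2\bigr]\,du .
\end{equation}

\begin{definition}
A \emph{mergeable sketch} is a map $S$ on the subsets of $\cC$ such that
$S(\omega)$ and $S(\omega')$ determine $S(\omega\cup\omega')$. A cell $c$ is
\emph{free} in $\omega$ if $S(\omega\cup\{c\})\ne S(\omega)$.
\end{definition}

A cell that is not free in $\omega$ is not free in any superset of $\omega$. Let
$T_c$ be the first time at which $c$ is not free in $\omega_t$. The expected
number of state changes caused by darts in $c$ is $p_c\,\E T_c$.

\section{The Fisher Information of a State Change}\label{sect:changes}

A cell of \PCSA{} with rate $p$ changes state once. Its Fisher information is
$p^2/(e^{pt}-1)$, whose integral against $t\,dt$ is $I_0$. We prove that no
mergeable sketch gets more out of a state change. For the application we also
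need to vary the number of darts in only some of the cells.

\begin{theorem}\label{thm:changes}
For every mergeable sketch there are functions $J_c(t)\ge0$, $c\in\cC$, with the
following properties.
\begin{enumerate}
\item[(a)] If $g(\omega)$ depends only on $S(\omega)$, then for all $t>0$ and
$\cC'\subseteq\cC$,
\[
 \Bigl(\sum_{c\in\cC'}p_c\,\E D_cg(\omega_t)\Bigr)^2
 \le\Var g(\omega_t)\cdot\sum_{c\in\cC'}p_cJ_c(t).
\]
\item[(b)] $\int_0^\infty tJ_c(t)\,dt\le I_0\,\E T_c$ for every cell $c$.
\end{enumerate}
In particular, the Fisher information $I(t)$ of $S(\omega_t)$ about $t$ satisfies
$\int_0^\infty tI(t)\,dt\le I_0\sum_cp_c\,\E T_c$.
\end{theorem}

We treat one cell at a time. All that matters is the family of sets in which that
cell is free. So fix a nonempty family $\cA$ of subsets of $\cC$ that is closed
under taking subsets and does not contain $\cC$. Let $T$ be the time at which
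$\omega_t$ leaves $\cA$.

\subsection{A Riccati Equation}

The next two lemmas are proved in Appendix~\ref{app:ode}.

\begin{lemma}\label{lem:compare}
Let $f$ be differentiable on $(0,\infty)$ with $f'\ge-af$, where $a$ is
continuous. If $f=O(1/t)$ and $a\ge2/t-O(1)$ as $t\to0$, then $f\ge0$.
\end{lemma}

\begin{lemma}\label{lem:riccati}
There is a function $J(\omega,t)$, smooth in $t>0$, such that
\begin{equation}\label{eq:riccati}
  \partial_tJ=LJ-J^2 .
\end{equation}
It vanishes for $\omega\notin\cA$. For $\omega\in\cA$ it is positive, and equals
$1/t+O(1)$ as $t\to0$. Moreover, $J(\omega\cup\{c\},t)\le J(\omega,t)$ for all
$\omega$ and $c$.
\end{lemma}

The purpose of $J$ is to bound each term of~\eqref{eq:var} from below.

\begin{lemma}\label{lem:verify}
If $F$ vanishes outside $\cA$, then
\[
  \bigl(\E F(\omega_t)\bigr)^2\le
  J(\emptyset,t)\int_0^t\E\bigl[(P_{t-u}F)(\omega_u)^2\bigr]\,du .
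\]
\end{lemma}

\begin{proof}
Let $F_u=P_{t-u}F$ and $J_u=J(\cdot,t-u)$. Both vanish outside $\cA$, where we
set $F_u^2/J_u=0$. For any real $q$ we have $b^2/k\ge2qb-q^2k$ if $k>0$, with
equality when $q=b/k$. The inequality also holds for $b=k=0$ under our
convention. At $\omega\in\cA$, take $q=F_u(\omega)/J_u(\omega)$. Then
\[
  L(F_u^2/J_u)\ge2q\,LF_u-q^2LJ_u,\qquad
  \partial_u(F_u^2/J_u)=-2q\,LF_u+q^2(LJ_u-J_u^2).
\]
Adding these shows that $\Phi(u)=\E[(F_u^2/J_u)(\omega_u)]$ satisfies
$\Phi'(u)\ge-\E[F_u(\omega_u)^2]$. Now integrate over $(0,t)$. We have
$\Phi(0)=(\E F(\omega_t))^2/J(\emptyset,t)$, and $\Phi(u)\to0$ as $u\to t$.
\end{proof}

\subsection{The Effective Size of a Cell}

Let $\beta(z)=z/(e^z-1)$. Since $1/\beta(z)=\int_0^1e^{zu}du$, this is a smooth
bijection from $\mathbb R$ to $(0,\infty)$ with $\beta'<0$ and $\beta(0)=1$. We
have
\begin{equation}\label{eq:beta}
  z\beta'=\beta-\beta^2-z\beta,\qquad|\beta'|\le1,\qquad|\beta'|\le\beta .
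\end{equation}
The identity is a direct calculation. The inequalities hold because
$\beta(z)+z=e^z\beta(z)=\beta(-z)$ is increasing.

If $\cA$ consists of the sets that avoid one cell of rate $p$, then
$J=\beta(pt)/t$ on $\cA$. In general, we define the \emph{effective size}
$\kappa(\omega,t)$, for $\omega\in\cA$, by
\[
  J(\omega,t)=\beta\bigl(\kappa(\omega,t)\,t\bigr)/t .
\]
It stays bounded as $t\to0$. The next lemma is the source of the sharp constant.

\begin{lemma}\label{lem:monotone}
For every $\omega\in\cA$, the effective size $\kappa(\omega,t)$ is nondecreasing
in $t$.
\end{lemma}

\begin{proof}
Write $z=\kappa t$ and $\kappa'=\partial_t\kappa$. Put $Y=-LJ$ and
$W=Y-\kappa J$, where $\kappa J$ is taken to be $0$ outside $\cA$. Then $Y$ and
$W$ vanish outside $\cA$. On $\cA$, the identity in~\eqref{eq:beta} gives
$\partial_tJ=\beta'(z)\kappa'-J^2-\kappa J$. Comparing with~\eqref{eq:riccati},
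\begin{equation}\label{eq:W}
  W=|\beta'(z)|\,\kappa' .
\end{equation}
So we must show that $W\ge0$. From $\partial_tJ=-Y-J^2$ we get
$\partial_tY=LY+L(J^2)$, and hence
\[
  \partial_tW=LW+\bigl(L(\kappa J)+\kappa Y\bigr)
     +\bigl(L(J^2)+\kappa J^2\bigr)-\kappa'J .
\]
Let a superscript $c$ denote evaluation at $\omega\cup\{c\}$. With sums taken
over those $c$ for which $\omega\cup\{c\}\in\cA$,
\begin{align*}
  L(\kappa J)+\kappa Y&=\sum_cp_cJ^c(\kappa^c-\kappa),\\
  L(J^2)+\kappa J^2&=-JW-\sum_cp_cJ^c(J-J^c).
\end{align*}
Together with~\eqref{eq:W}, this gives
\[
  \partial_tW=LW-\Bigl(1+\frac1{|\beta'(z)|}\Bigr)JW
  +\sum_cp_cJ^c\bigl[(\kappa^c-\kappa)-(J-J^c)\bigr].
\]
We have $\kappa^c\ge\kappa$ because $J^c\le J$. Since $|\beta'|\le1$, it follows
that $J-J^c\le\kappa^c-\kappa$. Hence the last sum is nonnegative.

Now use downward induction on $|\omega|$. If $W\ge0$ on the proper supersets of
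$\omega$, then $LW\ge-rW$ at $\omega$, where $r=\sum_{c\notin\omega}p_c$. So
$\partial_tW\ge-aW$, with $a=r+(1+1/|\beta'(z)|)J\ge2J$. As $t\to0$ we have
$2J=2/t+O(1)$ and $W=O(1/t)$. Lemma~\ref{lem:compare} gives $W\ge0$ at $\omega$.
\end{proof}

\begin{lemma}\label{lem:integral}
$\int_0^\infty tJ(\emptyset,t)\,dt\le I_0\,\E T$.
\end{lemma}

\begin{proof}
Keep the notation of the last proof, and fix $\omega\in\cA$. By~\eqref{eq:W},
Lemma~\ref{lem:monotone}, and $|\beta'|\le\beta$,
\[
  tY=|\beta'(z)|\,t\kappa'+\beta(z)\kappa
  \le\beta(z)(t\kappa'+\kappa)=\beta(z)\,\partial_tz .
\]
Since $z\to0$ as $t\to0$, we get $\int_0^\tau tY\,dt\le\int_0^\infty\beta=I_0$ for
every $\tau>0$. So the function $A(\omega)=\int_0^\tau tJ(\omega,t)\,dt$ satisfies
$-LA\le I_0$ on $\cA$, and it vanishes outside $\cA$. By Dynkin's formula,
\[
  A(\emptyset)=\E\int_0^T(-LA)(\omega_u)\,du\le I_0\,\E T .
\]
Let $\tau\to\infty$.
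\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:changes}]
If $c$ is never free then $D_cg=0$; we set $J_c=0$ and ignore $c$. Otherwise let
$\cA$ be the family of sets in which $c$ is free, and let
$J_c(t)=J(\emptyset,t)$. Part (b) is Lemma~\ref{lem:integral}. The function
$D_cg$ vanishes outside $\cA$, so~\eqref{eq:var} and Lemma~\ref{lem:verify} give
\[
  \Var g(\omega_t)\ge\sum_cp_c\,\frac{(\E D_cg(\omega_t))^2}{J_c(t)} .
\]
Part (a) follows by Cauchy--Schwarz. For the last claim, take $\cC'=\cC$ and let
$g$ be the score of $S(\omega_t)$. Then (a) reads
$I(t)^2\le I(t)\sum_cp_cJ_c(t)$.
\end{proof}

\section{From Algorithms to Linear Sketches}\label{sect:linear}

\subsection{Approximate Periods of a Sum}

Suppose that many independent random vectors each fall short of the uniform
entropy by about $D$. We show that their sum is nearly invariant under the short
vectors of a lattice whose index is about $e^D$.

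\begin{lemma}\label{lem:periods}
Let $z_1,\ldots,z_R$ be independent random vectors in $[B]^d$, with sum $Z$. Put
\[
  D=\frac1R\sum_{j=1}^R\bigl(d\ln B-H(z_j)\bigr),\qquad
  N=\bigl\lceil(6/\eps)\,e^{(1+\eps)(D+1)}\bigr\rceil,
\]
and assume that $B\ge2dN$. There is a homomorphism $\varphi$ from $\Z^d$ onto a
group $G$ with $|G|\le N$, such that every element of $G$ has a preimage of
$\ell_1$-norm at most $N$, and
\[
  \TV(Z,Z+v)\le N^2\|v\|_1/\sqrt R\qquad\text{for all }v\in\ker\varphi .
\]
\end{lemma}

\begin{proof}
The function $v\mapsto\TV(Z,Z+v)$ is even and subadditive. Call $v$ a
\emph{period} if $\TV(Z,Z+v)\le N/\sqrt R$.

\emph{Step 1: any set $V$ of $N$ points in $\{0,\ldots,N-1\}^d$ contains two that
differ by a period.} Let $\mu_j$ be the law of $z_j$, let $f_j=B^d\mu_j$, and let
$\Theta=(1+\eps)(D+1)$. For a uniformly random $j$, the variable $\ln f_j(z_j)$
has mean $D$. Its negative part has mean at most $\max_f f\ln(1/f)<1$. By
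Markov's inequality it exceeds $\Theta$ with probability at most $1/(1+\eps)$.
So the restrictions $\mu_j'$ of $\mu_j$ to $\{f_j\le e^\Theta\}$ have average mass
at least $\eps/2$.

Let $o_j(w)=\sum_z\min\{\mu_j(z),\mu_j(z+w)\}$. Nonnegative numbers $\alpha_v$
satisfy
\[
  \sum_{\{v,v'\}}\min\{\alpha_v,\alpha_{v'}\}\ge\sum_v\alpha_v-\max_v\alpha_v ,
\]
where the first sum is over pairs of distinct points of $V$. Apply this with
$\alpha_v=\mu_j'(z-v)$, sum over $z$, and average over $j$. The maximum is at
most $e^\Theta B^{-d}$, and it is nonzero for at most $(B+N)^d\le2B^d$ values of
$z$. Therefore
\[
  \frac1R\sum_j\sum_{\{v,v'\}}o_j(v-v')\ge N\eps/2-2e^\Theta\ge1,
\]
and some difference $w=v-v'$ has $\sum_jo_j(w)\ge R/N^2$.

Put $\pi_j(z)=\min\{\mu_j(z),\mu_j(z+w)\}$. Then
$\mu_j(z)\ge\frac12(\pi_j(z)+\pi_j(z-w))$. So $z_j$ can be generated in such a
way that, with probability $o_j(w)$, it is a random vector plus an independent
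fair bit times $w$. Let $k$ be the number of $j$ for which this happens. Given
everything except the fair bits, $Z$ is a constant plus
$\mathrm{Bin}(k,\frac12)\cdot w$. The distance between this binomial and its
shift by one equals its largest probability, which is at most $(k+1)^{-1/2}$.
Hence
\[
  \TV(Z,Z+w)^2\le\E\frac1{k+1}=\int_0^1\prod_j\bigl(1-o_j(w)u\bigr)\,du
  \le\frac1{\sum_jo_j(w)}\le\frac{N^2}R .
\]

\emph{Step 2: a lattice generated by periods.} For $i=1,\ldots,d$ in turn, let
$a_i$ be the least positive integer for which there is a period
\[
  w_i=a_ie_i+\sum_{j<i}c_{ij}e_j\qquad\text{with }|c_{ij}|<a_j .
\]
We claim that $a_i$ exists and that $a_1\cdots a_i<N$. Suppose that
$A=a_1\cdots a_{i-1}<N$, and let $a=\lceil N/A\rceil$. By Step 1, two points of
the box $\prod_{j<i}[0,a_j)\times[0,a)$ differ by a period. Its last nonzero
coordinate cannot have index $j<i$, by the minimality of $a_j$. So $a_i\le a-1$,
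which proves the claim.

Let $G$ be the quotient of $\Z^d$ by the lattice generated by the $w_i$. The box
$\prod_i[0,a_i)$ is a system of representatives. So $|G|<N$, and each
representative has norm at most $\sum_i(a_i-1)<N$.

\emph{Step 3: short lattice vectors are sums of few periods.} Let
$v=\sum_ik_iw_i$, so that $v_j=k_ja_j+\sum_{i>j}k_ic_{ij}$. Put
$K_j=\sum_{i\ge j}|k_i|$. If $a_j=1$ then all $c_{ij}$ vanish, and
$K_j=K_{j+1}+|v_j|$. Otherwise $K_j\le2K_{j+1}+|v_j|$. The second case occurs at
most $\log N$ times, so $K_1\le N\|v\|_1$. The lemma follows by subadditivity.
\end{proof}

\subsection{The Reduction}

Applied to the whole memory, Lemma~\ref{lem:periods} would need streams of length
exponential in $s$. We avoid this by splitting the universe into blocks and
working with a block that receives a small share of the memory. Let
\[
  M=\lfloor m^{1/20}\rfloor\ge n,\qquad K=\lfloor\sqrt{\ln n}\rfloor,\qquad
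  d_\ell=\lfloor n^{\ell/K}/2\rfloor\quad(\ell\in[K]).
\]
For large $n$ we can fix disjoint blocks of $d_1,\ldots,d_K$ coordinates.

\begin{prop}\label{prop:linear}
Suppose that an $s$-bit algorithm, with $s\le\eps^{-2}\ln n\log\log m$, estimates
the cardinality of strict streams with standard error $\eps$. Then there are an
index $\ell\in[K]$, a random variable $\sigma$ that determines a homomorphism
$\varphi:\Z^{d_\ell}\to G$, and a randomized decoder, such that:
\begin{enumerate}
\item[(a)] $|G|\le M$ always, and
$\E\ln|G|\le(1+\eps)(s\ln2)/K+O(\ln\eps^{-1})$.
\item[(b)] Let $x\in\Z^{d_\ell}$ with $x\ge0$ and $\|x\|_1\le M^5$, and let
$\lambda=\|x\|_0+d_1+\cdots+d_{\ell-1}$. The output of the decoder on
$(\sigma,\varphi(x))$ is within total variation distance $o(1)$ of a random
variable $\hat\lambda$ with $\E(\hat\lambda-\lambda)^2\le\eps^2\lambda^2$.
\end{enumerate}
\end{prop}

\begin{proof}
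Let $R=M^{15}$ and $B=2M^2$. Draw vectors $z_1,\ldots,z_R$ whose coordinates, in
all the blocks, are independent and uniform in $[B]$. The stream begins with $R$
segments. Segment $j$ inserts $z_j$ and is padded with null updates to length
$nB$. Let $S_j$ be the state after it. Write $z_j^\ell$ for the part of $z_j$ in
block $\ell$, and $z_j^{>\ell}$ for the part in the later blocks. The chain rule
gives
\[
  \sum_{\ell=1}^KI\bigl(z_j^\ell;S_j\mid\rho,S_{j-1},z_j^{>\ell}\bigr)
  =I(z_j;S_j\mid\rho,S_{j-1})\le s\ln2 .
\]
Fix an $\ell$ for which the $\ell$th term, averaged over $j$, is at most
$(s\ln2)/K$. Let
\[
  \sigma=(\rho,S_1,\ldots,S_R,z_1^{>\ell},\ldots,z_R^{>\ell}).
\]
Conditioning on $\sigma$ imposes a separate constraint on each $z_j$. So the
$z_j$ remain independent, and $z_j$ has its conditional law given
$(\rho,S_{j-1},S_j,z_j^{>\ell})$. Let $D$ and $N$ be the parameters of
Lemma~\ref{lem:periods} for the conditional laws of $z_1^\ell,\ldots,z_R^\ell$.
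Since $z_j^\ell$ is uniform and independent of $(\rho,S_{j-1},z_j^{>\ell})$,
\[
  \E D\le(s\ln2)/K=o(\ln M).
\]
Hence $N\le M$ with probability $1-o(1)$. In that case $B\ge2d_\ell N$, and we
take $\varphi$ from the lemma. Otherwise we take the trivial group. This
proves~(a).

Given $x$, append a last segment that moves block $\ell$ to $x$ and the later
blocks to zero, changing each coordinate monotonically. The earlier blocks are
left alone, and all their entries are positive. The stream is strict, its length
is at most $2RnB+M^5\le m$, and its cardinality is $\lambda$. So the output
$\hat\lambda$ satisfies $\E(\hat\lambda-\lambda)^2\le\eps^2\lambda^2$.

This output has the form $\psi(\sigma,x-Z)$, where $Z=\sum_jz_j^\ell$. Extend
$\psi$ arbitrarily to all arguments. The decoder picks a preimage $x'$ of
$\varphi(x)$ with $\|x'\|_1\le M$, samples $Z$ from its law given $\sigma$, and
returns $\psi(\sigma,x'-Z)$. By Lemma~\ref{lem:periods}, the distance between the
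two outputs is at most $\Pr(N>M)+M^2(M^5+M)/\sqrt R=o(1)$.
\end{proof}

\section{A Sharp Lower Bound on All Turnstile Algorithms}\label{sect:lower}

\begin{theorem}\label{thm:lower}
Let $n$ be sufficiently large in terms of $\eps$, and let $m\ge n^{20}$. In the
\textsc{random oracle} model, an algorithm that estimates the cardinality of
strict streams with standard error $\eps$ must use
\[
  s\ge\bigl(1-O(\eps)\bigr)\,\frac{\ln n\cdot\log\log m}{I_0\,\eps^2}
  \quad\text{bits}.
\]
\end{theorem}

We may assume that $s\le\eps^{-2}\ln n\log\log m$. Take $\ell$, $\sigma$,
$\varphi$, and the decoder from Proposition~\ref{prop:linear}, and write
$d=d_\ell$.

\subsection{The Hard Distribution}

Let
\[
  k=\lceil1/\eps\rceil,\qquad y=\lfloor(\ln M)/(2k)\rfloor,\qquad
  Q=\operatorname{lcm}(1,\ldots,y).
\]
Then $\log y=(1-o(1))\log\log m$. Since $Q\le3^y$~\cite{Han72}, we have
$Q^k\le M$.

The cells are the pairs $(i,j)\in[d]\times\{0,\ldots,k\}$, and $j$ is the
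\emph{type} of the cell. The input distribution has two parameters,
\[
  u\in[a,b]=\bigl[n^{(\ell-1)/K}\ln n,\;n^{\ell/K}/\ln n\bigr]
  \qquad\text{and}\qquad t\in[u/2,u].
\]
Each cell receives an independent Poisson number of darts. The mean is $u/(kd)$
for type $0$ and $t/(kd)$ for the other types. Each dart in cell $(i,j)$ adds
$Q^jU$ to $x_i$, where $U$ is a fresh uniform element of $[M^3]$. All of this is
independent of $\sigma$. The expected number of darts is
\[
  \bar\lambda=t+u/k\le(1+2\eps)t .
\]

For a set $\omega$ of cells, define the subgroup
\[
  \Gamma(\omega)=\bigl\langle Q^j\varphi(e_i):(i,j)\in\omega\bigr\rangle
  \subseteq G .
\]
For fixed $\sigma$ this is a mergeable sketch, because
$\Gamma(\omega\cup\omega')=\Gamma(\omega)+\Gamma(\omega')$. The factors $U$ ensure
that $\varphi(x)$ reveals essentially nothing beyond $\Gamma$. The factors $Q^j$
ensure that $\Gamma$ changes rarely. The next two lemmas make this precise. Put
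$\eps'=(1+3\eps)\eps$.

\begin{lemma}\label{lem:estimator}
For each $u\in[a,b]$ there is a bounded function $g_u(\sigma,\Gamma)$ such that
$\E(g_u-\bar\lambda)^2\le(\eps't)^2$ for all $t\in[u/2,u]$.
\end{lemma}

\begin{proof}
Clip the output of the decoder to $[u/2+u/k,\,u+u/k]$. This interval contains
$\bar\lambda$ and has length at most $t$. So a change of $o(1)$ in total variation
changes the mean squared distance to $\bar\lambda$ by $o(t^2)$.

We have $\bar\lambda\to\infty$, $\bar\lambda=o(d)$, and
$d_1+\cdots+d_{\ell-1}=o(\bar\lambda)$. The expected number of pairs of darts that
share a coordinate is $\bar\lambda^2/(2d)=o(\bar\lambda)$. So with probability
$1-o(1)$ there are at most $n$ darts, $\|x\|_1\le M^5$, and
$\lambda=(1\pm o(1))\bar\lambda$. By Proposition~\ref{prop:linear}(b), the clipped
output has mean squared distance at most $(\eps+o(1))^2\bar\lambda^2$ from
$\bar\lambda$.

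Now condition on $\sigma$ and on the cells of the darts. Since $|G|\le M$, the
contribution of a dart to $\varphi(x)$ is within distance $M^{-2}$ of uniform on
the cyclic group $\langle Q^j\varphi(e_i)\rangle$. A sum of independent uniform
elements of subgroups is uniform on the sum of the subgroups. So if there are at
most $n$ darts, $\varphi(x)$ is within distance $n/M^2=o(1)$ of uniform on
$\Gamma$.

Let $g_u(\sigma,\Gamma)$ be the expected clipped output when the decoder is given
$\sigma$ and a uniform element of $\Gamma$. By Jensen's inequality,
$\E(g_u-\bar\lambda)^2\le(\eps+o(1))^2\bar\lambda^2\le(\eps't)^2$.
\end{proof}

For $\theta\in[\frac12,1]$, give the cells of type $0$ the rate $1/(\theta kd)$
and all other cells the rate $1/(kd)$. At time $t$ this process produces the
darts of our distribution with $u=t/\theta$. Let $\cC'$ be the set of cells of
type at least $1$.

\begin{lemma}\label{lem:few}
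For every $\sigma$ and $\theta$, we have
$\sum_{c\in\cC'}p_c\,\E T_c\le\ln|G|/\ln y$.
\end{lemma}

\begin{proof}
Call a dart \emph{big} if it multiplies $|\Gamma|$ by more than $y$. There are at
most $\ln|G|/\ln y$ big darts in the whole process.

Suppose that $(i,j)\in\cC'$ is free, that is, $Q^j\varphi(e_i)\notin\Gamma$. Then
the order of $Q^{j-1}\varphi(e_i)$ in $G/\Gamma$ does not divide $Q$, and so it
exceeds $y$. A dart in $(i,j-1)$ would therefore be big, and the rate of that
cell is at least the rate of $(i,j)$. Thus at every moment, the total rate of the
free cells in $\cC'$ is at most the rate of big darts. Integrate over time and
take expectations.
\end{proof}

Lemma~\ref{lem:few} says nothing about the cells of type $0$. This is why we vary
$t$ while holding $u$ fixed.

\subsection{The Lower Bound}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Apply Theorem~\ref{thm:changes} to $\Gamma$, for each $\sigma$ and $\theta$, and
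put $\cJ_\theta(t)=\E_\sigma\sum_{c\in\cC'}p_cJ_c(t)$. By part (b) of that theorem
and Lemma~\ref{lem:few},
\begin{equation}\label{eq:budget}
  \int_0^\infty t\,\cJ_\theta(t)\,dt\le I_0\,\frac{\E\ln|G|}{\ln y}.
\end{equation}

Fix $u$, and view $\E g_u$ as a function of $t$. Its derivative is
$\E\sum_{c\in\cC'}p_cD_cg_u$. Use Theorem~\ref{thm:changes}(a) for each $\sigma$,
then Cauchy--Schwarz over $\sigma$, and then Lemma~\ref{lem:estimator}:
\[
  \partial_t\,\E g_u\le\sqrt{\E\Var(g_u\mid\sigma)}\,\sqrt{\cJ_{t/u}(t)}
  \le\eps't\sqrt{\cJ_{t/u}(t)} .
\]
Lemma~\ref{lem:estimator} also shows that $\E g_u$ grows by at least
$u/2-2\eps'u$ as $t$ goes from $u/2$ to $u$. So the derivative has average at
least $1-4\eps'$. For $\theta$ uniform in $[\frac12,1]$, Jensen's inequality now
gives
\[
  \E_\theta\bigl[(\theta u)^2\cJ_\theta(\theta u)\bigr]
  \ge\Bigl(\frac{1-4\eps'}{\eps'}\Bigr)^2=\frac{1-O(\eps)}{\eps^2}.
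\]
Integrate this against $du/u$ over $[a,b]$. For each $\theta$, substitute
$t=\theta u$ and apply~\eqref{eq:budget}. The result is
\[
  \frac{1-O(\eps)}{\eps^2}\,\ln\frac ba\le I_0\,\frac{\E\ln|G|}{\ln y}.
\]
We have $\ln(b/a)=(1-o(1))(\ln n)/K$. By Proposition~\ref{prop:linear}(a),
\[
  s\ge\bigl(1-O(\eps)\bigr)\frac{\ln n\cdot\log y}{I_0\,\eps^2}
       -O(K\ln\eps^{-1}).
\]
The theorem follows, since $K\le\sqrt{\ln n}$ and
$\log y=(1-o(1))\log\log m$.
\end{proof}

\section{A Matching \PCSA-based Sketch}\label{sect:upper}

The sketch in this section is assembled from known parts: counters modulo a
random prime~\cite{KNW10a,Wang23}, and evenly spaced cell sizes~\cite{PW21}. What
must be checked is that a statistically efficient estimator works at every
cardinality, with hash functions of negligible size.

\begin{theorem}\label{thm:upper}
Let $n$ be sufficiently large in terms of $\eps$, and let $m\ge n^{20}$. In the
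\textsc{standard model}, the cardinality of any stream can be estimated with
standard error $\eps$ using
\[
  \bigl(1+O(\sqrt\eps)\bigr)\,\frac{\ln n\cdot\log\log m}{I_0\,\eps^2}
  \quad\text{bits}.
\]
\end{theorem}

Choose a uniformly random prime $P\in[P_0,2P_0]$, where $P_0=\ln m\cdot\ln\ln m$.
Call a coordinate $i$ \emph{live} if $x_i\not\equiv0\pmod P$, and let $\lambda'$
be the number of live coordinates. A nonzero $x_i$ is divisible by at most
$\ln m/\ln P_0$ of the $\Omega(P_0/\ln P_0)$ candidate primes. By Markov's
inequality, $\lambda'=(1-o(1))\lambda$ with probability $1-o(1)$.

All hash functions are chosen independently from $k$-wise independent families,
where $k$ now denotes a large constant depending on $\eps$. One of them,
$r:[n]\to\mathbb F_P$, is shared by all counters. The others take uniform values
on a dyadic grid in $(0,1]$ of spacing $\Theta(n^{-3})$. The \emph{counter} with
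hash function $h$ and \emph{density} $q$ stores
\[
  \sum_{i\,:\,h(i)\le q}r(i)\,x_i\bmod P .
\]
It is \emph{empty} if the sum includes no live coordinate. The next lemma is
proved in Appendix~\ref{app:hash}.

\begin{lemma}\label{lem:counter}
Fix $P$, and let $\lambda q\le\eps^{-3}$. If $k$ and $n$ are large enough in terms
of $\eps$, a counter of density $q$ is empty with probability
$(1-q)^{\lambda'}\pm\eps^{25}$. The probability that it is zero but not empty is
at most $\eps^{25}$.
\end{lemma}

Let $\nu=1/(I_0\eps^2)$ and $w=\lceil2\nu\ln\eps^{-1}\rceil+1$. The sketch has
three parts.
\begin{itemize}
\item \emph{The main array.} For each integer $a$ such that $p_a=e^{-a/\nu}$ lies
in $[\eps/(2n),2/\eps]$, there is a counter of density $1-e^{-p_a}$ with hash
function $h_{a\bmod w}$.

\item \emph{A rough estimate.} The algorithm of~\cite{KNW10a} returns a
$(1\pm\eta)$-approximation of $\lambda$ with probability $2/3$, in
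$O(\eta^{-2}\log n\,(\log\eta^{-1}+\log\log m))$ bits. We take $\eta=\eps^{2/3}$
and let $\lambda_0$ be the median of $O(\log\eps^{-1})$ independent copies,
clipped to $[\frac12,2n]$. For $\lambda\ge1$ it fails with probability at most
$\eps^{20}$.

\item \emph{A guard against outliers.} For each of three further hash functions,
there are counters of densities $2^{-b}$, $0\le b\le\log n$. For each of the
three, take the largest $2^b$ whose counter is nonzero, or $0$ if there is none.
Let $\Lambda$ be the least of these three numbers.
\end{itemize}
The estimator takes one step of Fisher scoring from $\lambda_0$. Let
$t_a=p_a\lambda_0$, and let $Z_a$ indicate that counter $a$ is zero. With sums
over the \emph{window} $\{a:\eps\le t_a\le1/\eps\}$, put
\[
  U=\sum_a\frac{t_a(e^{-t_a}-Z_a)}{1-e^{-t_a}},\qquad
  \cI=\sum_a\frac{t_a^2}{e^{t_a}-1},\qquad
  \lambda_1=\lambda_0\Bigl(1+\frac U{\cI}\Bigr).
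\]
The output $\hat\lambda$ is $\lambda_1$ clipped to $[0,\eps^{-3}\Lambda]$.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
It suffices to achieve standard error $(1+O(\eps^{2/3}))\eps$ and then rescale
$\eps$.

\emph{Space.} The main array has $(1+o(1))\nu\ln n$ counters of
$(1+o(1))\log\log m$ bits. Relative to this, the rough estimate costs
$O(\eps^{2/3}\log\eps^{-1})$ and the guard costs $O(\eps^2)$. The prime and the
hash functions take $O(kw(\log n+\log\log m))$ bits, which is a relative cost of
$o(1)$.

\emph{The guard.} If $\lambda=0$ then $\Lambda=0$ and the output is correct, so
let $\lambda\ge1$. Let $\mathcal G$ be the event that the rough estimate succeeds
and $\lambda'=(1-o(1))\lambda$. It depends only on $(P,\lambda_0)$, and fails with
probability at most $2\eps^{20}$.

If $\Lambda\ge\tau\lambda$, then each of the three hash functions maps some
nonzero coordinate into $(0,1/(\tau\lambda)]$. This has probability at most
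$\tau^{-3}$, so $\E(\Lambda^2\mid P,\lambda_0)\le3\lambda^2$. Since
$(\hat\lambda-\lambda)^2\le\lambda^2+\eps^{-6}\Lambda^2$, the failure of
$\mathcal G$ contributes $O(\eps^{14})\lambda^2$ to the mean squared error.

From now on fix $(P,\lambda_0)$ in $\mathcal G$. Let $q$ be the largest density
in the guard with $\lambda q\le\eps^{-3}$. Either $q=1$ or
$\lambda q>\eps^{-3}/2$. By Lemma~\ref{lem:counter}, all three counters of density
$q$ are nonzero with probability $1-O(\eps^3)$. In that case
$\eps^{-3}\Lambda\ge\lambda$, and clipping does not increase the error. If
$\eps^{-3}\Lambda<\lambda$, the error is at most $\lambda$. So
$\E(\hat\lambda-\lambda)^2\le\E(\lambda_1-\lambda)^2+O(\eps^3)\lambda^2$.

\emph{The main estimate.} The window has at most $w\le\eps^{-3}$ counters, and
they use distinct hash functions $h$, so they are empty independently. Write
$\lambda'=(1+\xi)\lambda_0$, where $|\xi|=O(\eps^{2/3})$. By
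Lemma~\ref{lem:counter}, the $Z_a$ are jointly within distance $\eps^{20}$ of
independent bits with means $e^{-(1+\xi)t_a}$. Comparing the sum with an integral
gives
\[
  \cI=\nu\int_\eps^{1/\eps}\frac{z}{e^z-1}\,dz\pm O(1)=(1\pm O(\eps))\,\eps^{-2}.
\]
In particular $|U/\cI|=O(\eps^{-2})$ always. So replacing the $Z_a$ by the
independent bits changes the mean squared error by $O(\eps^{16})\lambda^2$. For
the independent bits, Taylor expansion in $\xi$ gives
\[
  \E U=\xi\cI+O(\xi^2\nu),\qquad\Var U=\cI+O(|\xi|\nu).
\]
Indeed, the remainder for counter $a$ is $\xi^2$ or $|\xi|$ times
$O(t_a(1+t_a)^2e^{-t_a/2})$, and these factors sum to $O(\nu)$. Therefore
\[
  \E(\lambda_1-\lambda')^2
  =\lambda_0^2\Bigl(\frac{1+O(|\xi|)}{\cI}+O(\xi^4)\Bigr)
  \le\bigl(1+O(\eps^{2/3})\bigr)\eps^2\lambda^2 .
\]
Since $\lambda'=(1-o(1))\lambda$, this completes the proof.
\end{proof}

\section{The \AMS{} Sketch is Optimal}\label{sect:F2}

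\begin{theorem}\label{thm:F2}
Let $\eps^{-4}\le n\le m$. In the \textsc{random oracle} model, an algorithm that
estimates $F_2$ with standard error $\eps$ must use
\[
  s\ge\bigl(2-O(\sqrt\eps)\bigr)\,\eps^{-2}\bigl(\log m-O(\log\eps^{-1})\bigr)
  \quad\text{bits}.
\]
In the \textsc{standard model}, $(2+O(\eps^2))\,\eps^{-2}(\log m+O(1))$ bits
suffice.
\end{theorem}

The upper bound is classical~\cite{AMS99,CCF04,TZ12}. Send the coordinates to
$k=\lceil2/\eps^2\rceil$ counters by a universal hash function, with $4$-wise
independent signs. The sum of the squared counters has mean $F_2$ and variance at
most $2F_2^2/k$. The counters lie in $[-m,m]$, and the hash functions take
$O(\log n)$ bits.

For the lower bound, let $T=\lceil\eps^{-4}\rceil$ and
$B=\lfloor m/(2T^2)\rfloor$. We may assume that $B>T^4$, as otherwise the bound is
vacuous. We use $T$ coordinates and $T$ segments. Segment $v$ inserts the vector
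$\lfloor y_v\rfloor$, where $y_v$ is a point of the torus $[0,B)^T$, and is padded
to length $TB$. Let $S_v$ be the state after it. Let $a=(a_1,\ldots,a_T)$ consist
of independent uniform points of the torus, and let $Z_1,\ldots,Z_T$ be
independent standard Gaussian vectors in $\mathbb R^T$. Here $\|\cdot\|$ is the
Euclidean norm.

\subsection{The Cost of a Scale}

The first lemma is a form of de Bruijn's identity~\cite{Stam59}. It says that
information about the input must be paid for separately at every scale.

\begin{lemma}\label{lem:debruijn}
Let $y_v=a_v+\sqrt t\,Z_v\bmod B$ for all $v$, and put
\[
  k_v(t)=\sum_{j\le v}\E\bigl\|\E(Z_j\mid\rho,a,S_v)\bigr\|^2 .
\]
Then $\int_0^\infty k_v(t)\,dt/t\le2s\ln2$.
\end{lemma}

\begin{proof}
Fix $\rho$, and let $\pi_S(a,t)=\Pr(S_v=S\mid\rho,a)$. Discard the states for
which this vanishes identically. The other $\pi_S$ are smooth and positive, and
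satisfy $\partial_t\pi_S=\frac12\Delta_a\pi_S$. Integration by parts on the torus
gives
\[
  \frac d{dt}\,\E_a\Bigl(-\sum_S\pi_S\ln\pi_S\Bigr)
  =\frac12\,\E_a\sum_S\frac{\|\nabla_a\pi_S\|^2}{\pi_S}.
\]
Differentiating the Gaussian density gives
$\nabla_{a_j}\pi_S=\pi_S\,\E(Z_j\mid\rho,a,S_v=S)/\sqrt t$. Averaging over
$\rho$, we find that $H(S_v\mid\rho,a)$ increases by $\int k_v(t)\,dt/(2t)$ over
any interval of values of $t$. This entropy lies between $0$ and $s\ln2$.
\end{proof}

Put $\bar k=s/\log(B/T^4)$. Averaging Lemma~\ref{lem:debruijn} against $dt/t$,
we can fix a scale $t\in[T^2,B^2/T^6]$ at which
\begin{equation}\label{eq:scale}
  \sum_{v<T}v\,k_v(t)\le T^2\bar k/2 .
\end{equation}
It remains to show that $\bar k\ge(2-O(\sqrt\eps))/\eps^2$.

\subsection{The Lower Bound}

We give all segments a small common drift. To notice it, the algorithm must
correlate each segment with what it remembers of the earlier ones.

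\begin{proof}[Proof of Theorem~\ref{thm:F2}]
For $\theta\in[0,\sqrt\eps]$, let $\mu$ be an independent centered Gaussian vector
with covariance $(\theta/T)\,\mathrm{Id}$, and let
\[
  y_v=a_v+\sqrt t\,(\mu+Z_v)\bmod B .
\]
After the $T$ segments, delete $\sum_v\lfloor a_v\rfloor$. The stream has length
at most $2T^2B\le m$. Put $c(\theta)=(1+\theta)T^2$. Let $g$ be the output divided
by $t$ and clipped to $[c(0),c(\sqrt\eps)]$. It is a function of $(\rho,a,S_T)$.

\emph{Accuracy.} Write $c=c(\theta)$ and $\Sigma_v=Z_1+\cdots+Z_v$. The
probability that the reduction modulo $B$ affects some coordinate is at most
$T^2\cdot2\sqrt t/B\le2/T$. If it affects none, the final vector satisfies
\[
  x/\sqrt t=T\mu+\Sigma_T+e,\qquad\|e\|\le T^{3/2}/\sqrt t\le\sqrt T,
\]
where $e$ is the rounding error. The variable $\|T\mu+\Sigma_T\|^2$ has mean $c$
and standard deviation $c\sqrt{2/T}$. So on this event, $\|x\|^2/t-c$ has
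$L^2$-norm $O(c/\sqrt T)=O(\eps^2)c$. On the complementary event we use
$|g-c|\le c$. The guarantee of the algorithm now gives
\begin{equation}\label{eq:accuracy}
  \sqrt{\E(g-c)^2}\le\bigl(\eps+O(\eps^2)\bigr)c
  \le\bigl(1+O(\sqrt\eps)\bigr)\eps T^2 .
\end{equation}
Applying this at $\theta=0$ and $\theta=\sqrt\eps$ shows that the average of
$\partial_\theta\E g$ over $[0,\sqrt\eps]$ is at least $(1-O(\sqrt\eps))T^2$.

\emph{Sensitivity.} For fixed $(\rho,a)$, the value $g$ is a bounded function of
$(\mu+Z_1,\ldots,\mu+Z_T)$. Differentiating the Gaussian density, we get
\begin{align*}
  \partial_\theta\E g
  &=\frac1{2T}\,\E\,\Delta_\mu\E(g\mid\rho,a,\mu)
   =\frac1{2T}\,\E\bigl[(g-c)(\|\Sigma_T\|^2-T^2)\bigr]\\
  &=\frac1T\,\E\Bigl[(g-c)\Bigl(\sum_v\langle\Sigma_{v-1},Z_v\rangle
       +\frac12\sum_v\bigl(\|Z_v\|^2-T\bigr)\Bigr)\Bigr].
\end{align*}
Given $(\rho,a,\mu,S_{v-1})$, the pair $(g,Z_v)$ is determined by
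$Z_v,\ldots,Z_T$, so it is independent of $\Sigma_{v-1}$. We may therefore replace
$\Sigma_{v-1}$ by
\[
  \hat\Sigma_{v-1}=\E(\Sigma_{v-1}\mid\rho,a,\mu,S_{v-1}).
\]
For each fixed $\mu$, the points $a_v+\sqrt t\,\mu$ are again independent and
uniform on the torus. Hence $\E\|\hat\Sigma_v\|^2\le v\,k_v(t)$, by
Cauchy--Schwarz. The terms $\langle\hat\Sigma_{v-1},Z_v\rangle$ are martingale
differences, so by~\eqref{eq:scale} their sum has second moment at most
$T^2\bar k/2$. The term $\frac12\sum_v(\|Z_v\|^2-T)$ has second moment $T^2/2$.
By Cauchy--Schwarz and~\eqref{eq:accuracy},
\[
  \partial_\theta\E g\le
  \bigl(1+O(\sqrt\eps)\bigr)\,\eps T^2\,\frac{\sqrt{\bar k}+1}{\sqrt2}.
\]
Comparing this with the average derivative gives
$\bar k\ge(2-O(\sqrt\eps))/\eps^2$. Finally, $s=\bar k\log(B/T^4)$, and
$\log(B/T^4)=\log m-O(\log\eps^{-1})$.
\end{proof}

\section{Conclusion}\label{sect:conclusion}

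When deletions are allowed, the \PCSA{} and \AMS{} sketches are optimal among all
algorithms, down to the leading constant. In both cases the memory must be paid
for scale by scale. For cardinality, $\log\log m$ bits buy one state change, and a
state change buys at most $\pi^2/6$ units of Fisher information. For the second
moment, every doubling of the norm costs $2/\eps^2$ bits.

Our methods leave two questions unanswered.
\begin{itemize}
\item What is the constant for \emph{unrestricted} algorithms on insertion-only
streams? Both of our lower bounds end with a segment that deletes almost
everything, and we know of no substitute for it.

\item What lies between the two theorems? For the moments $F_p$ with $0<p<2$, and
for cardinality when the final entries are bounded by a constant, sketches of
both kinds compete. We do not know which design wins.
\end{itemize}

\appendix

\section{Proofs from Section~\ref{sect:changes}}\label{app:ode}

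\subsection{Proof of Lemma~\ref{lem:compare}}

Let $E(t)=\exp\int_1^ta$. Then $fE$ is nondecreasing. As $t\to0$ we have
$E(t)=O(t^2)$, and so $fE\to0$. Hence $f\ge0$.\qed

\subsection{Proof of Lemma~\ref{lem:riccati}}

Set $J=0$ outside $\cA$. Equation~\eqref{eq:riccati} holds there, because the
complement of $\cA$ is closed under taking supersets. We construct $J$ on $\cA$ by
downward induction on $|\omega|$, maintaining that $tJ$ is real analytic on
$[0,\infty)$. Given $\omega\in\cA$, put
\[
  r=\sum_{c\notin\omega}p_c,\qquad
  b(t)=\sum_{c\notin\omega}p_cJ(\omega\cup\{c\},t)\ge0 .
\]
We must solve $J'=b-rJ-J^2$. The substitution $J=v'/v$ turns this into
\[
  v''+rv'=bv .
\]
The coefficient $b$ has at most a simple pole at $0$, so the indicial exponents
there are $0$ and $1$. The Frobenius method, applied to the larger exponent, gives
an analytic solution $v=t+O(t^2)$. It extends to $[0,\infty)$ because the equation
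is linear. Since $(e^{rt}v')'=e^{rt}bv$, both $v$ and $v'$ stay positive for
$t>0$. Thus $J=v'/v$ is positive, and $tJ$ is analytic with value $1$ at $t=0$.

For monotonicity, fix $c$ and let $f=-D_cJ$. We show that $f\ge0$ by downward
induction on $|\omega|$. This is clear if $\omega\cup\{c\}\notin\cA$. Otherwise
$f=O(1)$ as $t\to0$. Write $J^c=J(\omega\cup\{c\},\cdot)$. Since $D_c$ commutes
with $L$,
\[
  \partial_tf=Lf-(J+J^c)f\ge-(r+J+J^c)f,
\]
by the induction hypothesis. Lemma~\ref{lem:compare} completes the proof.\qed

\section{Proofs from Section~\ref{sect:upper}}\label{app:hash}

\subsection{Proof of Lemma~\ref{lem:counter}}

Rounding $q$ down to the grid changes $(1-q)^{\lambda'}$ by $O(n^{-2})$, so assume
that $q$ is a multiple of the grid spacing. Let
\[
  \gamma=\binom{\lambda'}{k}q^k\le\eps^{-3k}/k!\,,
\]
and choose $k$ so that the right side is at most $\eps^{25}/2$.

By the Bonferroni inequalities, the probability that the counter is empty lies
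between the inclusion--exclusion sums of orders $k-1$ and $k$. These sums differ
by $\gamma$, and they are the same as under full independence. So the probability
is within $\gamma$ of $(1-q)^{\lambda'}$.

The counter includes $k$ or more live coordinates with probability at most
$\gamma$. If it includes between $1$ and $k$ of them, its value is uniform in
$\mathbb F_P$, by the $k$-wise independence of $r$. So it is zero but not empty
with probability at most $\gamma+1/P$, which is at most $\eps^{25}$ for large
$n$.\qed

\end{document}
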